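\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Hypothesis}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\title[A Widder theorem for the KdV equation]{A Widder theorem for the KdV equation:\\ all smooth solutions with given data on a half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all real smooth solutions of the KdV equation on a strip $\R\times(0,T)$ that take prescribed smooth bounded initial values on $x>0$. Nothing is assumed about the solution at spatial infinity, or as $t\to0$ on $x\le0$. These solutions correspond bijectively to the Herglotz functions satisfying one moment condition, and each is given by a Fredholm determinant. For the defocusing mKdV equation with zero data on $x>0$, the space of all solutions is homeomorphic to the unit ball of real $H^\infty$, and the Tracy--Widom distribution gives a sharp bound on every one of them.
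\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper starts from a question raised by Zakharov (see \cite{DZZ}) and taken up by Rybkin in \cite{Ryb18}: how far beyond decaying and periodic data does the \emph{inverse scattering transform} (IST) for the \emph{KdV equation}
\begin{equation}
\partial_tu-6u\partial_xu+\partial_x^3u=0 \label{KdV}
\end{equation}
reach? Rybkin showed that a locally bounded profile which is bounded below and decays fast enough at $+\infty$ generates a classical solution, given by the determinant of a Hankel operator. No condition at $-\infty$ is needed. This leaves two questions. What is the most general object that can stand on the left as initial data? And does the IST produce \emph{all} solutions?

Let us recall what is known. The IST of \cite{GGKM} was extended to step-type data in \cite{Ryb10,GR,Ryb18}, and to singular Miura data on a left half-line in \cite{GRR}. Decay at $+\infty$ has since been removed for smooth data. Kotani \cite{Kot} and Zhang \cite{Zhang} solve \eqref{KdV} for bounded data with finitely many bounded derivatives, and Wang \cite{Wang} proves global well-posedness in the space $C_b^\infty(\R)$ of functions bounded with all derivatives. Kong, Kotani and Zhang \cite{KKZ} admit some smooth data unbounded below, under a moment condition on the negative spectrum. For rough decaying data the sharp Sobolev thresholds are $H^{-1}$ for KdV \cite{KV} and $H^{-1/2}$ for mKdV \cite{HKV}. Uniqueness without decay is known among bounded solutions \cite{CKV}. Each of these works fixes a class of data and constructs or compares solutions within a prescribed class.

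For parabolic equations there are results of a different kind. Widder \cite{Wid} showed that \emph{every} nonnegative solution of the heat equation on a strip has a measure as its initial trace and is given by the Poisson formula. For equations with absorption the traces are more general objects \cite{MV}. We know of no such classification for a dispersive equation, and linear theory suggests that there should be none: there is no positivity, and $\partial_tu+\partial_x^3u=0$ has nonzero smooth solutions with zero data \cite[Theorem 8.6.7]{Hor}. We show that for the KdV equation there is one, and that it needs no sign or growth condition. Our only assumption concerns the initial values on the right.

\begin{condition}\label{Cond}
The function $q$ is real and smooth on $[0,\infty)$, and bounded with all its derivatives.
\end{condition}

For $0<T\le\infty$ let $\mathcal S_T(q)$ be the set of \emph{all} real solutions $u\in C^\infty(\R\times(0,T))$ of \eqref{KdV} that extend smoothly to $(0,\infty)\times[0,T)$ with
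\[
u(x,0)=q(x),\qquad x>0 .
\]

Let $\mathcal N$ be the set of \emph{Herglotz functions}, i.e.\ analytic functions on $\C^+$ with $\Im m\ge0$, together with the constant $\infty$. It is compact for locally uniform convergence in the Riemann sphere. Let $m_+$ be the Titchmarsh--Weyl function of $q$. To $m\in\mathcal N$ we attach the Herglotz function
\begin{equation}
G=-\frac1{m+m_+}, \label{G}
\end{equation}
its representing measure $\rho$, and the number
\begin{equation}
T(m)=\sup\Big\{t>0:\ \int_{-\infty}^0e^{8t|\lambda|^{3/2}}d\rho(\lambda)<\infty\Big\},\qquad \sup\emptyset=0. \label{life}
\end{equation}

We also need one reference solution. Extend $q$ to a real function in $C_b^\infty(\R)$. By \cite[Theorem 1.1]{Wang}, equation \eqref{KdV} has a solution $u_0\in C^\infty(\R_t;C_b^\infty(\R_x))$ with this initial value. (If $q=0$, take $u_0=0$.) Let $G_0$ be given by \eqref{G} with the left Weyl function of $u_0(\cdot,0)$ in place of $m$. Let $\psi(x,t,z)$ be the solution of the Lax system \eqref{Lax} for $u_0$ with $\psi=1$ and $\partial_x\psi=m_+(z)$ at $x=t=0$. Put
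\[
D_h=\{z:\ |z|>h^2,\ \pi/3<\arg z<5\pi/3\},
\]
with positively oriented boundary, and define a complex measure $\mu_h$ by
\begin{equation}
\int\Phi\,d\mu_h=\frac1{2\pi i}\int_{\partial D_h}\Phi\,(G-G_0)\,dz+\int_{(-\infty,-h^2)}\Phi\,d\rho . \label{mu}
\end{equation}
For large $h$ outside a null set the kernel
\begin{equation}
F(y,y',t)=\int\psi(y,t,z)\psi(y',t,z)\,d\mu_h(z) \label{F}
\end{equation}
does not depend on $h$. Let $\mathbb F_{x,t}$ be the operator with this kernel on $L^2(x,\infty)$.

\begin{theorem}[Main Theorem]\label{MainThm}
Let $q$ satisfy Hypothesis \ref{Cond} and let $0<T\le\infty$.
\begin{enumerate}
\item If $u\in\mathcal S_T(q)$, then $-\partial_x^2+u(\cdot,t)$ is in the limit point case at $\pm\infty$ for $0<t<T$. Its Weyl function $m_-(x,t,z)$ on $(-\infty,x)$ has the limit
\[
m=\lim_{x\downarrow0}\,\lim_{t\downarrow0}\,m_-(x,t,\cdot)\quad\text{in }\mathcal N,
\]
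which we call the \emph{initial trace} of $u$.
\item The map $u\mapsto m$ is a bijection of $\mathcal S_T(q)$ onto $\{m\in\mathcal N:T(m)\ge T\}$.
\item Its inverse is given by
\begin{equation}
u(x,t)=u_0(x,t)-2\partial_x^2\log\det(1+\mathbb F_{x,t}), \label{det}
\end{equation}
where $\mathbb F_{x,t}$ is trace class and $1+\mathbb F_{x,t}>0$.
\item For real $E$ the set $\mathcal N_E=\{m:\operatorname{supp}\rho\subset[E,\infty)\}$ is compact, and $m\mapsto u$ maps it homeomorphically onto a subset of $C^\infty(\R\times(0,\infty))$.
\end{enumerate}
\end{theorem}

Thus the IST produces all solutions, and the admissible data on the left are the Herglotz functions with $T(m)>0$. By de Branges' theorem (see \cite{Rem}), $\mathcal N$ is the set of Weyl functions of all canonical systems on a half-line. The Weyl function of a potential satisfies $m(k^2)\sim ik$ at infinity, so potentials account for only a thin part of $\mathcal N$. Among the other data are the impenetrable wall $m=\infty$, the point mass $m=ik+k^2$, and Krein strings with singular mass distribution. The KdV flow turns each of them instantly into a Schr\"odinger operator with a smooth potential on the whole line.

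The result takes its simplest form for the \emph{defocusing mKdV equation}
\begin{equation}
\partial_tv-6v^2\partial_xv+\partial_x^3v=0 . \label{mKdV}
\end{equation}
Let $\mathcal V_T$ be the set of all real smooth solutions on $\R\times(0,T)$ that extend smoothly to $(0,\infty)\times[0,T)$ with $v(x,0)=0$ for $x>0$. Let
\[
\mathcal B=\{R\in H^\infty(\C^+):\ \|R\|_\infty\le1,\ R(-\bar k)=\overline{R(k)}\},
\]
a compact set for locally uniform convergence. For $R\in\mathcal B$ let $\mathbb H^R_{x,t}$ be the Hankel operator on $L^2(0,\infty)$ with kernel
\begin{equation}
\frac1{2\pi}\int_{\R+i}e^{ik(y+y')}\,e^{2ikx+8ik^3t}R(k)\,dk . \label{H}
\end{equation}
Let $F_2$ be the Tracy--Widom distribution function \cite{TW}. For $-1\le r\le1$ let $Y_r$ be the solution of the Painlev\'e II equation $Y''=sY+2Y^3$ with $Y_r(s)/\operatorname{Ai}(s)\to r$ at $+\infty$. These are the Ablowitz--Segur solutions \cite{AS} for $|r|<1$ and the Hastings--McLeod solutions \cite{HM} for $r=\pm1$.

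\begin{theorem}\label{mThm}
\begin{enumerate}
\item The map
\begin{equation}
R\longmapsto v_R=\partial_x\log\frac{\det(1-\mathbb H^R_{x,t})}{\det(1+\mathbb H^R_{x,t})} \label{vR}
\end{equation}
is a homeomorphism of $\mathcal B$ onto $\mathcal V_T\subset C^\infty(\R\times(0,T))$. In particular, every $v\in\mathcal V_T$ extends to all $t>0$, and $\mathcal V_T$ is compact.
\item Every $v\in\mathcal V_T$ satisfies, for all real $x$ and $t>0$,
\begin{equation}
\int_x^\infty(y-x)\,v(y,t)^2dy\le-\log F_2\big(x/(3t)^{1/3}\big). \label{TW}
\end{equation}
Equality holds at some point if and only if $v=\pm(3t)^{-1/3}Y_1(x/(3t)^{1/3})$, and then it holds everywhere.
\item As $t\to\infty$ the profiles $(3t)^{1/3}v_R((3t)^{1/3}s,t)$ are precompact in $C^\infty(\R_s)$. They converge if and only if $r=\lim_{\varepsilon\downarrow0}R(i\varepsilon)$ exists, and then the limit is $Y_r$.
\end{enumerate}
\end{theorem}

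The bound \eqref{TW} does not depend on the data at all. It says that the Hastings--McLeod solution is a maximal solution, as the very singular and large solutions are for parabolic equations with absorption.

Several ingredients are borrowed. Moving the contour off the real line, so that the cubic exponential becomes rapidly decaying, is the central idea of \cite{Ryb10,GR,Ryb18}. Formula \eqref{det} is a continuous binary Darboux transformation (cf.\ \cite{MS,Ryb23}). A condition like $T(m)=\infty$ is among the sufficient conditions of \cite{KKZ}, and flows on canonical systems are discussed in \cite{Rem2}. That Weyl solutions remain Weyl under the flow is known under bounds on $u$ \cite{Ryb08,LY}. The steps we add are a proof of this last fact with no bound on $u$, the invertibility of $1+\mathbb F_{x,t}$ for an arbitrary Herglotz function, and the recovery of $m$ from the solution it generates.

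In Section \ref{prelim} we collect facts about the Lax system and the $m$-function. In Section \ref{direct} we attach an initial trace to an arbitrary solution. In Section \ref{inverse} we solve the inverse problem and prove Theorem \ref{MainThm}. Section \ref{modified} contains the proof of Theorem \ref{mThm}, and the last section discusses what remains open.

\section{The Lax system and the $m$-function}\label{prelim}

We write $z=k^2$ with $\Im k>0$, use a prime for $\partial_x$, and put $W(f,g)=fg'-f'g$. Herglotz functions are extended to $\C^-$ by complex conjugation.

\subsection{Lax solutions}

Let $u$ be a real smooth solution of \eqref{KdV} on a simply connected region, and let $\mathbb L(t)=-\partial_x^2+u(\cdot,t)$. The \emph{Lax system}
\begin{equation}
-\omega''+u\omega=z\omega,\qquad \partial_t\omega=(2u+4z)\omega'-u'\omega \label{Lax}
\end{equation}
is compatible and has a two-dimensional space of solutions, the \emph{Lax solutions}. The Wronskian of two of them is constant in $x$ and $t$. By Gronwall's inequality, a Lax solution with fixed Cauchy data at one point is entire in $z$ of order at most two.

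The following identity is of the type used by Kato \cite{Kato} for local smoothing. What matters to us is that $u$ does not appear in it.

\begin{lemma}\label{conslaw}
Let $\omega$ be a Lax solution, $p=|\omega|^2$, $e=|\omega'|^2$ and $a=\Re z$. Then
\begin{equation}
\partial_tp+p'''=6(e+ap)'. \label{id}
\end{equation}
\end{lemma}

\begin{proof}
With $J=\Im z\,\Im(\bar\omega\omega')$, system \eqref{Lax} gives
\[
\partial_tp=(2u+4a)p'-2u'p-8J,\qquad e'=(u-a)p'-2J,\qquad p''=2e+2(u-a)p .
\]
Differentiate the third relation, add the first, and use the second.
\end{proof}

\subsection{Titchmarsh--Weyl theory}

A finite Herglotz function has the form
\begin{equation}
G(z)=\alpha+\beta z+\int\Big(\frac1{\lambda-z}-\frac{\lambda}{1+\lambda^2}\Big)d\rho(\lambda),\qquad \int\frac{d\rho}{1+\lambda^2}<\infty, \label{Herg}
\end{equation}
and hence
\begin{equation}
|G(z)|\le C\,|G(i)|\,\frac{1+|z|^2}{|\Im z|}. \label{Hbound}
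\end{equation}

Let $V$ be a smooth real potential in the limit point case at $\pm\infty$. For nonreal $z$ let $\omega_\pm$ be its \emph{Weyl solutions}, those square integrable at $\pm\infty$. The Weyl functions $m_\pm(x,z)=\pm\omega_\pm'/\omega_\pm$ are Herglotz. By the Borg--Marchenko theorem, the pair $m_\pm(x,\cdot)$ at a single $x$ determines $V$ \cite{Ben}. We use the classical expansion \cite{Atk,CG}
\begin{equation}
\frac{\omega_\pm'}{\omega_\pm}=\pm\Big(ik+\frac{V}{2ik}\Big)+\frac{V'}{4k^2}+O(k^{-3}). \label{asym}
\end{equation}
It holds as $z\to\infty$ in closed sectors that avoid the real axis. The remainder depends only on the sector and on bounds for finitely many derivatives of $V$ in a fixed neighborhood of $x$. (Weyl disks over a fixed interval shrink exponentially, so the rest of $V$ plays no role.) For $V$ in a bounded subset of $C_b^\infty(\R)$ the expansion is uniform in $x$, and the sector may contain the negative axis.

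If $\omega_\pm$ are Lax solutions as well as Weyl solutions, then \eqref{Lax} and \eqref{asym} give
\begin{equation}
\partial_t\log\omega_\pm=\pm4ik^3+O(1/k). \label{tasym}
\end{equation}

\section{Initial traces of arbitrary smooth solutions}\label{direct}

\subsection{Weyl solutions under the flow}

\begin{lemma}\label{Weyl}
Let $u$ be a real smooth solution of \eqref{KdV} on $(-\infty,x_0]\times[t_1,t_2]$, where $t_1<t_2$.
\begin{enumerate}
\item Let $\Re z>0$ and $\Im z>0$. A Lax solution that is square integrable at $-\infty$ at time $t_1$ is so at time $t_2$.
\item $\mathbb L(t_1)$ is in the limit point case at $-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a nonzero Lax solution put $P(x)=\int_{t_1}^{t_2}p\,dt$ and $Q(x)=\int_{t_1}^{t_2}e\,dt$. We have $P>0$. Indeed, if $\omega(x,\cdot)\equiv0$, the second equation in \eqref{Lax} gives $\omega'(x,\cdot)\equiv0$, because $2u+4z\ne0$. Integrating \eqref{id} yields
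\begin{equation}
P''-6Q-6aP=\mathrm{const}+\int_x^{x_0}\big(p(y,t_2)-p(y,t_1)\big)dy . \label{PQ}
\end{equation}

(1) If the claim fails, the right side of \eqref{PQ} tends to $+\infty$ as $x\to-\infty$. By Cauchy--Schwarz, $(P')^2\le4PQ$. So on some half-line
\[
P''\ge\frac32\frac{(P')^2}{P}+6aP,\qquad\text{that is,}\qquad (P^{-1/2})''+3aP^{-1/2}\le0 .
\]
Since $a>0$, Sturm comparison shows that no positive function satisfies this on a half-line.

(2) Suppose not, and fix $z$ as in (1). Take two Lax solutions with Wronskian one, and let $p$ and $e$ now denote sums over both. By (1), $\int_{-\infty}^{x_0}p(y,t)dy$ is finite for every $t\in[t_1,t_2]$. It is lower semicontinuous in $t$, so by Baire's theorem it is bounded on a subinterval, of length $\delta$ say. Replace $[t_1,t_2]$ by that subinterval. Then $P\in L^1(-\infty,x_0)$. The Wronskian gives $pe\ge1$, hence $PQ\ge\delta^2$, and \eqref{PQ} gives
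\[
P''\ge6\delta^2/P-C .
\]
Integrate this against $\eta(x+n)$, where $0\le\eta\in C_c^\infty$ and $\int\eta=1$. As $n\to\infty$ the left side tends to $0$. By Jensen's inequality the right side tends to $+\infty$, a contradiction.
\end{proof}

Now let $u\in\mathcal S_T(q)$. Its Lax solutions are defined on
\[
\Pi_T=\big(\R\times(0,T)\big)\cup\big((0,\infty)\times\{0\}\big),
\]
and at $t=0$ they extend to $x=0$. Let $\theta_u,\phi_u$ be the Lax solutions with Cauchy data $(1,0)$ and $(0,1)$ at that point, and put $\psi_u=\theta_u+m_+\phi_u$.

\begin{proposition}\label{trace}
Part (1) of Theorem \ref{MainThm} holds. If $m$ is the trace of $u$, then for nonreal $z$ and $0<t<T$ the functions
\[
\psi_u\qquad\text{and}\qquad\chi_u:=G\psi_u+\phi_u
\]
are Weyl solutions of $\mathbb L(t)$ at $+\infty$ and $-\infty$, respectively. The Green function of $\mathbb L(t)$ is
\begin{equation}
\chi_u(y)\psi_u(y')=G\,\psi_u(y)\psi_u(y')+\phi_u(y)\psi_u(y'),\qquad y\le y'. \label{Green}
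\end{equation}
As $z\to\infty$ along any nonreal ray,
\begin{equation}
\frac{\psi_u(1,t,z)}{\psi_u(1,0,z)}=e^{4ik^3t}\big(1+O(k^{-1})\big),\qquad
\frac{\chi_u(1,t,z)}{\chi_u(1,0,z)}=e^{-4ik^3t}\big(1+O(k^{-1})\big). \label{ray}
\end{equation}
\end{proposition}

\begin{proof}
The reflection $(x,t)\to(-x,-t)$ preserves \eqref{KdV} and \eqref{Lax}. Apply the reflected Lemma \ref{Weyl} on $[1,\infty)\times[0,t]$. It shows that $\mathbb L(t)$ is limit point at $+\infty$. It also shows that, for $z$ in the first quadrant, the Weyl solution at time $t$ evolves backwards into a solution square integrable at $+\infty$ at time $0$, hence into a multiple of $\psi_u$. So $\psi_u'(1,t,z)-m_+(1,t,z)\psi_u(1,t,z)$ vanishes in the first quadrant, and by analyticity in $\C^+$.

At $-\infty$ the limit point property is Lemma \ref{Weyl}(2). Fix $t_0\in(0,T)$ and let $\omega$ be the Lax solution with $\omega=1$ and $\omega'=-m_-(1,t_0,z)$ at $(1,t_0)$. For $z$ in the first quadrant $\omega$ is Weyl at $-\infty$ at every $t\in(0,T)$. For $t>t_0$ this is Lemma \ref{Weyl}(1). For $t<t_0$ it holds because the Weyl solution at time $t$ evolves into a multiple of $\omega$. Analyticity again extends this to $\C^+$.

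Thus $m_-=-\omega'/\omega$. As $t\downarrow0$ and then $x\downarrow0$, the vector $(\omega,\omega')$ tends to a nonzero vector. Hence $m_-$ converges pointwise in the Riemann sphere, and by compactness it converges in $\mathcal N$, to some $m$. The Cauchy data of $\chi_u$ are $(G,-mG)$, or $(0,1)$ if $m=\infty$, so $\chi_u$ is a multiple of $\omega$. Formula \eqref{Green} follows from $W(\psi_u,\chi_u)=1$.

Finally, $u$ is smooth on $[\frac12,\frac32]\times[0,t]$, so \eqref{tasym} holds at $x=1$ uniformly on $(0,t]$. Integrating it gives \eqref{ray}.
\end{proof}

\subsection{What the trace determines}

\begin{proposition}\label{unique}
If $u\in\mathcal S_T(q)$ has trace $m$, then $T(m)\ge T$. Two elements of $\mathcal S_T(q)$ with the same trace coincide.
\end{proposition}

\begin{proof}
Fix $t\in(0,T)$. The function $\psi_u(1,t,z)e^{-ik-4ik^3t}$ is analytic for large $z$ in the sector $|\arg z-\pi|\le\pi/8$, and of order at most two there. By \eqref{asym} and \eqref{ray} it tends to $1$ on both boundary rays. By the Phragm\'en--Lindel\"of theorems it tends to $1$ on the negative axis:
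\[
\psi_u(1,t,-s^2)^2\sim e^{8s^3t-2s},\qquad s\to\infty .
\]
By \eqref{Green}, the representing measure of the diagonal Green function at $x=1$ equals $\psi_u(1,t,\lambda)^2d\rho(\lambda)$ for $\lambda<\inf q$. This measure integrates $(1+\lambda^2)^{-1}$. Hence $T(m)\ge t$.

Let $\tilde u$ have the same trace. We argue as in Bennewitz's proof \cite{Ben} of the Borg--Marchenko theorem. At the point $(1,t)$ form
\[
M(z)=\begin{pmatrix}\psi_{\tilde u}&\chi_{\tilde u}\\ \psi_{\tilde u}'&\chi_{\tilde u}'\end{pmatrix}
\begin{pmatrix}\psi_{u}&\chi_{u}\\ \psi_{u}'&\chi_{u}'\end{pmatrix}^{-1}
=\begin{pmatrix}\theta_{\tilde u}&\phi_{\tilde u}\\ \theta_{\tilde u}'&\phi_{\tilde u}'\end{pmatrix}
\begin{pmatrix}\theta_{u}&\phi_{u}\\ \theta_{u}'&\phi_{u}'\end{pmatrix}^{-1}.
\]
The two expressions agree because $m_+$ and $G$ are the same for $u$ and $\tilde u$. The second shows that $M$ is entire of finite order, with $\det M=1$. On nonreal rays \eqref{ray} shows that $\psi_{\tilde u}/\psi_u$ and $\chi_{\tilde u}/\chi_u$ are $1+O(k^{-1})$. By \eqref{asym}, $\psi_u\chi_u=O(k^{-1})$ and the logarithmic derivatives are $O(k)$. So on these rays
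\[
M_{11}=\psi_{\tilde u}\chi_u'-\chi_{\tilde u}\psi_u'\to1,\qquad M_{12}=\chi_{\tilde u}\psi_u-\psi_{\tilde u}\chi_u\to0 .
\]
An entire function of finite order that is bounded on every nonreal ray is constant. Hence $M_{11}=M_{22}=1$ and $M_{12}=0$. Then $M_{21}=\psi_{\tilde u}'/\psi_{\tilde u}-\psi_u'/\psi_u\to0$ on nonreal rays, so $M=I$. Thus $u(\cdot,t)$ and $\tilde u(\cdot,t)$ have the same Weyl functions at $x=1$, and they coincide.
\end{proof}

\section{The IST for arbitrary Herglotz data}\label{inverse}

In this section $m\in\mathcal N$ and $0<T'<T(m)$. We write $\theta,\phi,\psi$ and $\chi=G_0\psi+\phi$ for the Lax solutions of $u_0$, and $\mathbb L_0(t)$ for its Schr\"odinger operator. Proposition \ref{trace} applies to $u_0$. By Lemma \ref{Weyl} with $t_1=0$, the trace of $u_0$ is the left Weyl function of $u_0(\cdot,0)$.

\subsection{The Marchenko kernel}

Choose $h_0$ so large that for $0\le t\le T'$ we have $u_0\ge1-h_0^2$ and, on $\overline{D_{h_0}}$,
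\[
|\partial_x\log\psi-ik|\le1,\qquad|\partial_t\log\psi-4ik^3|\le1 .
\]
This is possible by \eqref{asym} and \eqref{tasym}. Expressing higher derivatives through \eqref{Lax}, we get on $\overline{D_{h_0}}$
\begin{equation}
|\partial_x^j\partial_t^l\psi(x,t,z)|\le C|k|^{n}e^{|x|}\,\big|e^{ikx+4ik^3t}\big|, \label{psibound}
\end{equation}
with $C$ and $n$ depending on $j,l$. In $\overline{D_{h_0}}$ we have $\Im k\ge|k|/2$, and on its two boundary rays $ik^3=-|k|^3$.

We use only those $h>h_0$ for which $\log|\lambda+h^2|$ is locally $\rho$-integrable. Almost every $h$ qualifies, and for these $G$ is integrable on the circle $|z|=h^2$. Let $h<H$, and let $\Phi$ be meromorphic near the closure of $D_h\setminus D_H$, with no poles on its boundary or on $\R$. Inserting \eqref{Herg} and using Fubini's and Cauchy's theorems, we find
\begin{equation}
\int\Phi\,d(\mu_h-\mu_H)=\sum\operatorname{Res}\,\Phi\,(G-G_0), \label{Cauchy}
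\end{equation}
the sum being over the poles of $\Phi$ in $D_h\setminus\overline{D_H}$. Indeed, the contour integral contributes $-\int_{(-H^2,-h^2)}\Phi\,d\rho$ besides the residues, and this cancels the second term of \eqref{mu}.

\begin{lemma}\label{kernel}
The kernel $F$ is real, symmetric and independent of $h$. Let $(x,t)$ range over a compact subset of $\Pi_{T'}$. Then $F$ is smooth for $y,y'\ge x$, and each of its derivatives is $O(e^{-B(y+y')})$ for every $B$. After a shift to $L^2(0,\infty)$, the operator $\mathbb F_{x,t}$ is a smooth function on $\Pi_{T'}$ with values in the trace class. Finally,
\begin{equation}
F(y,y',0)=0,\qquad y,y'>0 . \label{Fzero}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Hbound}, $G-G_0=O(z)$ on the rays. There \eqref{psibound} supplies the factor $e^{-8t|k|^3}$ if $t>0$, and a factor $e^{-c|k|}$ if $x>0$. On the negative axis the integrand is $O(e^{8T's^3+Cs})$ at $\lambda=-s^2$, which is $\rho$-integrable since $T'<T(m)$. So \eqref{F} and its derivatives converge absolutely and are $O(e^{-(h/2-1)(y+y')})$. For the same reason $\mathbb F_{x,t}$ and its derivatives are absolutely convergent integrals of rank one operators.

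Independence of $h$ follows from \eqref{Cauchy}, so $h$ may be taken as large as we like. The kernel is real by conjugation symmetry. At $t=0$ and $y,y'>0$ the function $\psi(y)\psi(y')$ is $O(e^{-c|k|})$ throughout $D_h$. The computation that gave \eqref{Cauchy} then applies to $D_h$ itself and gives \eqref{Fzero}.
\end{proof}

We also need a bound on $\psi$ in the complementary sector.

\begin{lemma}\label{sector}
Fix $x\in\R$ and $t\in(0,T')$. For large nonreal $z$ with $|\arg z|\le\pi/3$,
\[
\|\psi(\cdot,t,z)\|_{L^2(x,\infty)}\le C|z|^2/|\Im z| .
\]
\end{lemma}

\begin{proof}
Here $a=\Re z\ge|k|^2/2$ and $\Im k\le|k|/2$. Let $b=\frac32|k|$, $c=|x|/t$ and $w(y)=(1+e^{-by})^{-1}$. Then $w'>0$ and $w'''\le b^2w'$. By \eqref{id} with $\omega=\psi$, for large $|k|$,
\[
\frac{d}{ds}\int w(y+cs)\,p(y,s)\,dy=\int\big(cw'+w'''-6aw'\big)p-6\int w'e\le0,
\]
since $c+b^2-6a\le c-\frac34|k|^2$. To justify the integrations by parts, note that $u_0$ is bounded with its derivatives. So $\psi$ decays exponentially at $+\infty$ and is $O(e^{(\Im k+1)|y|})$ at $-\infty$, uniformly in $s\le t$, and the same holds for its derivatives.

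At $s=0$ the integral is at most $\Im m_+/\Im z+C(1+|m_+|^2)$, which is $O(|z|^4/|\Im z|^2)$ by \eqref{Hbound}. At $s=t$ the weight is at least $1/2$ on $(x,\infty)$.
\end{proof}

\subsection{Positivity of the Marchenko operator}

\begin{theorem}\label{positive}
For all real $x$ and $0<t<T'$ the operator $1+\mathbb F_{x,t}$ is positive and invertible.
\end{theorem}

\begin{proof}
Introduce the Weyl matrix
\[
\mathcal M=G\begin{pmatrix}1&m_+\\ m_+&m_+^2\end{pmatrix}+\begin{pmatrix}0&0\\0&m_+\end{pmatrix}.
\]
It is a matrix Herglotz function. This is clear if $m=\infty$, and otherwise
\[
\mathcal M=-\begin{pmatrix}m&1\\1&-1/m_+\end{pmatrix}^{-1}.
\]
Let $\Omega\ge0$ be its matrix measure, and define $\mathcal M_0,\Omega_0$ from $G_0$ in the same way. For real $f$ put
\[
\hat\psi(z)=\int f(y)\psi(y,t,z)\,dy,
\]
define $\hat\theta,\hat\phi$ likewise, and let $\mathbf f=(\hat\theta,\hat\phi)^{\top}$.

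\emph{Step 1: a Parseval identity.} We claim that for real $f\in C_c^\infty(x,\infty)$
\begin{equation}
\langle f,(1+\mathbb F_{x,t})f\rangle=\int_\R\mathbf f^{\top}d\Omega\,\mathbf f . \label{Pars}
\end{equation}
By \eqref{Green}, $\langle(\mathbb L_0(t)-z)^{-1}f,f\rangle$ differs from $\mathbf f^{\top}\mathcal M_0\mathbf f$ by a real entire function. Stieltjes inversion gives $\|f\|^2=\int\mathbf f^{\top}d\Omega_0\,\mathbf f$, and $\Omega_0$ is supported in $(-h^2,\infty)$. Next,
\[
\hat\psi^2(G-G_0)=\mathbf f^{\top}(\mathcal M-\mathcal M_0)\mathbf f .
\]
Let $\eta_N=(1-z/N)^4$, and let $\Gamma_N$ be the clockwise boundary of $\{|z|<N\}\setminus\overline{D_h}$. As in \eqref{Cauchy},
\begin{equation}
\frac1{2\pi i}\int_{\Gamma_N}\eta_N\hat\psi^2(G-G_0)\,dz=\int_{(-h^2,N)}\eta_N\,\mathbf f^{\top}d(\Omega-\Omega_0)\,\mathbf f . \label{trunc}
\end{equation}
The contour consists of a part of $\partial D_h$ and the arc $|z|=N$, $|\arg z|\le\pi/3$. Since $\hat\psi=z^{-n}\int(\mathbb L_0(t)^nf)\psi$ for every $n$, Lemma \ref{sector} and \eqref{Hbound} give on the arc
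\[
|\hat\psi|\le\frac{C_nN^{2-n}}{|\Im z|},\qquad|G-G_0|\le\frac{CN^2}{|\Im z|},\qquad|\eta_N|\le\frac{C|\Im z|^4}{N^4}.
\]
So the contribution of the arc tends to zero. Let $N\to\infty$ in \eqref{trunc}, using dominated convergence on $\partial D_h$ and on $(-h^2,0)$, and monotone convergence on $[0,\infty)$. On $(-\infty,-h^2)$ the function $m_+$ is real analytic, so $\mathbf f^{\top}d\Omega\,\mathbf f=\hat\psi^2d\rho$ there. Adding these contributions gives \eqref{Pars}. In particular $1+\mathbb F_{x,t}\ge0$.

\emph{Step 2: the kernel is trivial.} Let $f+\mathbb F_{x,t}f=0$ with $f$ real. By Lemma \ref{kernel}, $f$ decays faster than any exponential, so $\mathbf f$ is entire. Choose real $f_n\in C_c^\infty(x,\infty)$ with $e^{By}(f_n-f)\to0$ in $L^2$ for every $B$. Then $\mathbf f_n\to\mathbf f$ pointwise, and \eqref{Pars} and Fatou's lemma give $\int\mathbf f^{\top}d\Omega\,\mathbf f=0$. Since $\Omega\ge0$, the vector measure $d\Omega\,\mathbf f$ vanishes. For a bounded interval $I$ it follows that
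\[
\int_I\frac{d\Omega(\lambda)}{\lambda-z}\,\mathbf f(z)=\int_Id\Omega(\lambda)\,\frac{\mathbf f(z)-\mathbf f(\lambda)}{\lambda-z}
\]
is entire. Hence so is
\[
\mathcal M\mathbf f=G\hat\psi\binom{1}{m_+}+\binom{0}{m_+\hat\phi}.
\]
Put $g=G\hat\psi$ if $m\ne\infty$, and $g=\hat\psi=\hat\theta+m_+\hat\phi$ if $m=\infty$. In both cases $g$ is entire.

On the rays $\arg z=\pm\pi/3$ we have $g=O(e^{-t|z|^{3/2}})$ by \eqref{psibound}. Between them, $|g|\le C|z|^4/|\Im z|^2$ for large $z$, by Lemma \ref{sector}. Apply the maximum principle to $(1-z/N)^2g$ in the part of this sector where $|z|\le N$. It gives $|g|\le CN^2$ for $|z|\le N/2$, so $g=O(z^2)$ in the sector. Thus $g(\zeta^{2/3})/(1+\zeta)^2$ is bounded and analytic for $\Re\zeta>0$, and decays exponentially on the imaginary axis. Its logarithmic integral diverges, so it is zero.

Therefore $\hat\psi\equiv0$. But $\hat\psi(z)/\psi(x,t,z)$ is the Cauchy transform of $\tilde f\,d\sigma$, where $\sigma$ is the spectral measure of the Dirichlet operator on $(x,\infty)$ and $\tilde f$ is the eigenfunction transform of $f$. Hence $f=0$. Since $\mathbb F_{x,t}$ is compact, $1+\mathbb F_{x,t}$ is invertible.
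\end{proof}

\subsection{Proof of the main theorem}

By Lemma \ref{kernel} and Theorem \ref{positive}, formula \eqref{det} defines a real smooth function $u$ on $\Pi_{T'}$. The Marchenko equation
\begin{equation}
K(x,y,t)+F(x,y,t)+\int_x^\infty K(x,s,t)F(s,y,t)\,ds=0,\qquad y\ge x, \label{GLM}
\end{equation}
has a unique solution there. It is smooth and decays in $y$ faster than any exponential, with all derivatives.

\begin{lemma}\label{dress}
The function $u$ solves \eqref{KdV}. If $\omega$ is a Lax solution for $u_0$, then
\[
\mathbb D\omega(x,t)=\omega(x,t)+\int_x^\infty K(x,y,t)\,\omega(y,t)\,dy
\]
is a Lax solution for $u$ with the same $z$.
\end{lemma}

\begin{proof}
This is the standard dressing argument. If $\mu_h$ is replaced by one atom $c\delta_\zeta$, the formulas read
\[
u=u_0-2\partial_x^2\log\tau,\qquad\mathbb D\omega=\omega-\frac{c\psi(\zeta)}{\tau}\int_x^\infty\psi(\zeta)\omega,\qquad\tau=1+c\int_x^\infty\psi(\zeta)^2 .
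\]
This is the binary Darboux transformation, for which both assertions are classical \cite{MS}. Finitely many atoms give its iterate. So for a finitely supported complex measure the assertions hold wherever the determinant is nonzero: first for small weights, and then for all weights, since the identities are rational in them.

By \eqref{psibound}, $F$ is a limit of Riemann sums of \eqref{F}. The convergence holds with any fixed number of derivatives, both in trace norm and uniformly with the weight $e^{(h/2-2)(y+y')}$. The solution $\omega$ grows at most exponentially, and we may take $h$ large compared with its rate. The limiting determinant is nonzero, so the identities pass to the limit.
\end{proof}

By \eqref{Fzero}, at $t=0$, $x>0$ we have $K=0$ and $u=q$. Hence $u\in\mathcal S_{T'}(q)$, and
\[
\theta_u=\mathbb D\theta,\qquad\phi_u=\mathbb D\phi,\qquad\psi_u=\mathbb D\psi .
\]

\begin{lemma}\label{recover}
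The initial trace of $u$ is $m$.
\end{lemma}

\begin{proof}
Let $G_1$ correspond to the trace of $u$ by \eqref{G}. We must show that $G_1=G$. Fix $t\in(0,T')$, evaluate everything at $(1,t)$, and let $z\to\infty$ along the ray $\arg z=5\pi/6$.

By \eqref{GLM}, $K(1,y,t)=-\int\psi_u(1,t,\zeta)\psi(y,t,\zeta)\,d\mu_H(\zeta)$. Take $H$ large, depending on $z$. Then for $\zeta\in\operatorname{supp}\mu_H$
\[
\int_1^\infty\psi(y,t,\zeta)\chi(y,t,z)\,dy=\frac{W(\psi(\zeta),\chi(z))}{z-\zeta}.
\]
Consequently
\[
\mathbb D\chi(z)=\chi(z)-\int\Phi\,d\mu_H,\qquad\Phi(\zeta)=\psi_u(\zeta)\frac{W(\psi(\zeta),\chi(z))}{z-\zeta}.
\]
Since $W(\psi(z),\chi(z))=1$, the residue of $\Phi$ at $z$ is $-\psi_u(z)$. Use \eqref{Cauchy} to return to a fixed $h$. As $\mathbb D\chi=G_0\psi_u+\phi_u$, the result is
\[
G\psi_u+\phi_u=\mathbb D\chi+(G-G_0)\psi_u=\chi-\int\Phi\,d\mu_h .
\]
The right side is $O(|\chi(z)|+|\chi'(z)|)$, because $z$ stays away from $\operatorname{supp}\mu_h$ and $|\psi_u|(|\psi|+|\psi'|)$ is $|\mu_h|$-integrable by \eqref{psibound}. By \eqref{ray} and \eqref{asym}, $\psi_u\sim\psi$ and $|\psi|(|\chi|+|\chi'|)=O(1)$ on our ray. Hence $(G\psi_u+\phi_u)\psi_u=O(1)$.

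The same bound holds with $G_1$ in place of $G$, since that expression is the diagonal Green function of $u(\cdot,t)$. So $G-G_1=O(\psi_u^{-2})$. On our ray $\Re(ik^3)=|k|^3/\sqrt2$, and \eqref{ray} gives
\[
G-G_1=O\big(e^{-t|z|^{3/2}}\big).
\]
The function $(G_1+i)^{-1}-(G+i)^{-1}$ is bounded and analytic in $\C^+$ and obeys the same estimate. A nonzero bounded function cannot decay faster than every exponential along a ray, by the Ahlfors--Heins theorem \cite[Chapter 7]{Boas}. Thus $G_1=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Part (1) is Proposition \ref{trace}. By Proposition \ref{unique} the trace map is injective and takes values in $\{T(m)\ge T\}$. Conversely, let $T(m)\ge T$. The kernel $F$ does not depend on $h$, hence not on $T'$. So Lemmas \ref{dress} and \ref{recover} show that \eqref{det} is an element of $\mathcal S_T(q)$ with trace $m$. With Theorem \ref{positive} this proves (2) and (3).

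The map $m\mapsto G$ is continuous on $\mathcal N$, and $|G|\le1/\Im m_+$ on $\C^+$. Convergence of $G$ implies vague convergence of $\rho$. So $\mathcal N_E$ is closed, hence compact. If $m_n\to m$ in $\mathcal N_E$ and $-h^2<E$, then $G_n\to G$ on $\partial D_h$, with $|G_n|\le C|z|$ uniformly. By \eqref{psibound} and dominated convergence, the operators $\mathbb F_{x,t}$ converge in trace norm with all derivatives, locally uniformly. The determinants are positive, so the solutions converge in $C^\infty$. A continuous injection of a compact space into a Hausdorff space is a homeomorphism onto its image. This proves (4).
\end{proof}

\begin{remark}\label{vacuum}
Let $q=0$ and $u_0=0$. Then $m_+=ik$, $\psi=e^{ikx+4ik^3t}$, and
\begin{equation}
G=\frac{i(1+R)}{2k},\qquad\frac{G-G_0}{2\pi i}\,dz=\frac{R\,dk}{2\pi},\qquad R(k):=\frac{ik-m(k^2)}{ik+m(k^2)} . \label{R}
\end{equation}
Here $R$ is the reflection coefficient from the right: at $t=0$, $x>0$, the solution $\chi_u$ is a multiple of $e^{-ikx}+Re^{ikx}$. If $m$ is the Weyl function of a locally bounded potential that is bounded below, then \eqref{det} is the formula of \cite{Ryb18}.
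\end{remark}

\begin{remark}
If $u\in\mathcal S_T(q)$ is smooth up to $t=0$ on the whole line, Lemma \ref{Weyl} applies with $t_1=0$. Then $u(\cdot,0)$ is limit point at $-\infty$, and the trace is its Weyl function. So every smooth solution of the usual Cauchy problem whose data satisfy Hypothesis \ref{Cond} on the right is given by \eqref{det}.
\end{remark}

\section{The mKdV equation and the Tracy--Widom bound}\label{modified}

In this section $q=0$, and $m$ and $R$ are related by \eqref{R}.

\subsection{The Miura map}

\begin{lemma}\label{Schur}
The relation \eqref{R} is a homeomorphism between $\mathcal N_0$ and $\mathcal B$.
\end{lemma}

\begin{proof}
The constants $R=1$ and $R=-1$ correspond to $m=0$ and $m=\infty$, and we exclude them. Let $R\in\mathcal B$. Then $m=ikZ$, where $Z=(1-R)/(1+R)$ has positive real part and is real on the imaginary axis. The maximum principle for $\arg Z$ in the first quadrant gives $|\arg Z|\le\pi/2-\arg k$. Hence $0\le\arg m\le\pi$, and $m\in\mathcal N$. By \eqref{R}, $G$ is analytic off $[0,\infty)$, so $m\in\mathcal N_0$.

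Conversely, let $m\in\mathcal N_0$. Since $|G(iy)|\le1/\Im m_+(iy)\to0$, we have $G=\int_0^\infty(\lambda-z)^{-1}d\rho$, which is positive on $(-\infty,0)$. There $m=\sqrt{-z}-1/G$ is real analytic, nondecreasing and less than $\sqrt{-z}$. So it is negative. The maximum principle gives $\arg z\le\arg m\le\pi$ on $\C^+$. Hence $\Re(m/ik)\ge0$, that is, $|R|\le1$. Continuity in both directions follows from Vitali's theorem.
\end{proof}

\begin{lemma}\label{Miura}
The map $v\mapsto u=v^2+v'$ is a bijection of $\mathcal V_T$ onto the set of $u\in\mathcal S_T(0)$ with trace in $\mathcal N_0$. Replacing $v$ by $-v$ replaces $R$ by $-R$.
\end{lemma}

\begin{proof}
Let $v\in\mathcal V_T$. Then $u\in\mathcal S_T(0)$ by Miura's identity, and $\mathbb L(t)=\mathbb A^*\mathbb A\ge0$ with $\mathbb A=\partial_x-v$. By \eqref{Green}, $\psi_u(x,t,\lambda)^2d\rho=0$ on $(-\infty,0)$ for every $x$, so the trace lies in $\mathcal N_0$. The form $v\,dx+(2v^3-v'')dt$ is closed by \eqref{mKdV}. Let $\varphi$ be its primitive that vanishes at $t=0$, $x>0$. Then $e^\varphi$ solves \eqref{Lax} with $z=0$, so it equals $\theta_u(x,t,0)$. Thus
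\begin{equation}
v=\partial_x\log\theta_u(x,t,0), \label{vtheta}
\end{equation}
and the map is injective.

Now let $u$ have its trace in $\mathcal N_0$. Its Green function \eqref{Green} is analytic off $[0,\infty)$, so $\mathbb L(t)\ge0$. For $z<0$ the solution $\psi_u=\mathbb D\psi$ is positive and square integrable near $+\infty$. It has no zeros, since a zero would produce a negative Dirichlet eigenvalue on a half-line. Letting $z\uparrow0$ gives $\theta_u(x,t,0)\ge0$. A nontrivial solution has no double zeros, so $\theta_u(x,t,0)>0$. Define $v$ by \eqref{vtheta}. Then \eqref{Lax} gives $v^2+v'=u$ and $\partial_t\log\theta_u=2v^3-v''$. Hence $v\in\mathcal V_T$.

Finally, the Darboux transformation $\mathbb A$ takes Lax solutions for $v^2+v'$ to Lax solutions for $v^2-v'$ \cite{MS}. It preserves square integrability at $-\infty$. This follows by Cauchy--Schwarz from the identity
\[
\int\eta^2|\mathbb A\omega|^2=z\int\eta^2|\omega|^2-2\int\eta\eta'\,\bar\omega\,\mathbb A\omega
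\]
for real cutoffs $\eta$. At $t=0$, $x>0$ it takes $e^{-ikx}+Re^{ikx}$ to a multiple of $e^{-ikx}-Re^{ikx}$.
\end{proof}

\subsection{Proof of Theorem \ref{mThm}}

(1) Let $R\in\mathcal B$ and $t>0$. The contour in \eqref{F} may be moved to $\R+i$ in the $k$-plane, because $\Re(ik^3)\le-c|k|^2$ for large $k$ between the two contours. By \eqref{R}, $\mathbb F_{x,t}$ shifted to $L^2(0,\infty)$ is then $\mathbb H^R_{x,t}$. Theorem \ref{MainThm} and Lemmas \ref{Schur} and \ref{Miura} give a bijection between $\mathcal B$ and $\mathcal V_T$ under which $1\pm\mathbb H^R_{x,t}>0$ and
\[
v^2\pm v'=-2\partial_x^2\log\det(1\pm\mathbb H^R_{x,t}).
\]
The sum of these two identities is
\begin{equation}
v^2=-\partial_x^2\log\det\big(1-(\mathbb H^R_{x,t})^2\big). \label{vsq}
\end{equation}
In particular $v$ decays rapidly at $+\infty$. Integrating their difference from $+\infty$ gives \eqref{vR}. Continuity follows as in Theorem \ref{MainThm}(4).

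(2) Write $\mathbb H^R=\mathbb H^R_{x,t}$. By \eqref{vsq}, the left side of \eqref{TW} equals $-\log\det(1-(\mathbb H^R)^2)$. Identify $L^2(0,\infty)$ with the Hardy space $H^2(\C^+)$ by $\hat f(k)=\int_0^\infty e^{iky}f(y)dy$, and let $\mathbb M$ be multiplication by $R$. By \eqref{H}, $\mathbb H^R=\mathbb H^1\mathbb M$. The operators $\mathbb H^R$ and $\mathbb H^1$ are selfadjoint and $\|\mathbb M\|\le1$, so
\begin{equation}
(\mathbb H^R)^2=\mathbb H^1\mathbb M\mathbb M^*\mathbb H^1\le(\mathbb H^1)^2<1 . \label{order}
\end{equation}
After a dilation, $\mathbb H^1$ has the kernel $\operatorname{Ai}(y+y'+s)$ with $s=x/(3t)^{1/3}$. Its square is the Airy kernel on $(s,\infty)$, so $\det(1-(\mathbb H^1)^2)=F_2(s)$. This proves \eqref{TW}.

Equality in \eqref{TW} forces equality in \eqref{order}. The operator $\mathbb H^1$ is injective. Indeed, $\mathbb H^1f$ extends to an entire function of $y$, and if it vanishes then $\hat f=0$ on $\R+i$ by Fourier inversion. So $\mathbb H^1$ has dense range, and $\mathbb M^*$ is an isometry. The reproducing kernel at $k$ is an eigenvector of $\mathbb M^*$ with eigenvalue $\overline{R(k)}$. Hence $|R|=1$ in $\C^+$, and $R=\pm1$.

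It remains to identify the solutions with constant $R$. A change of variables in \eqref{H} gives
\begin{equation}
\ell\,v_R(\ell x,\ell^3t)=v_{R(\cdot/\ell)}(x,t),\qquad\ell>0 . \label{scale}
\end{equation}
So for a constant $r$ we have $v_r=(3t)^{-1/3}Y(x/(3t)^{1/3})$ for some $Y$. By \eqref{vR}, $Y/\operatorname{Ai}\to r$ at $+\infty$. Equation \eqref{mKdV} integrates to $Y''=sY+2Y^3$. Thus $Y=Y_r$.

(3) By \eqref{scale}, the profile at time $t$ is $v_{R(\cdot/\ell)}(s,1/3)$ with $\ell=(3t)^{1/3}$. Precompactness follows from (1).

The map $R\mapsto v_R(\cdot,1/3)$ is injective. Indeed, $u=v_R^2+v_R'$ decays faster than any exponential at $+\infty$, so at a fixed time it determines its Jost solutions $\mathbb De^{\pm(ikx+4ik^3t)}$. Its left Weyl solution is a multiple of
\[
\mathbb De^{-ikx-4ik^3t}+R\,\mathbb De^{ikx+4ik^3t},
\]
which determines $R$.

Since $\mathcal B$ is compact, the profiles therefore converge if and only if $R(\cdot/\ell)$ converges in $\mathcal B$. By Vitali's theorem this happens if and only if $R(i\varepsilon)$ has a limit $r$, and then $R(\cdot/\ell)\to r$. \qed

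\begin{remark}
Let $m$ be the Weyl function of a locally integrable potential $V\ge0$ on $(-\infty,0)$ that is not zero almost everywhere. Then $m(0-)<0$, so $r=-1$. The corresponding KdV solution satisfies
\[
(3t)^{2/3}u\big((3t)^{1/3}s,t\big)\to Y_1(s)^2-Y_1'(s),\qquad t\to\infty,
\]
locally uniformly with all derivatives. The limit is the solution generated by the wall $m=\infty$. It is the same whether $V$ is periodic, random, sparse or growing.
\end{remark}

\section{Conclusions}

The theorem of \cite{Ryb18} shows that the IST needs no condition on the data at $-\infty$. We have shown that it needs no condition on the solution at either infinity, and that the data on the left need not be a potential. The enlargement from potentials to Herglotz functions is final, because Theorem \ref{MainThm} accounts for every smooth solution. It also makes the space of solutions with a common lower spectral bound compact, and the universal bound and the long-time limits of Theorem \ref{mThm} are statements about this compact space.

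Three limitations should be stated. First, the data on the left are attained through convergence of Weyl functions. When $m$ comes from a potential, we have not proved pointwise convergence to that potential. Second, the data on the right are assumed smooth, so the rough decaying tails allowed in \cite{Ryb18} are not covered. Third, Theorem \ref{mThm}(3) settles the problem of long-time asymptotics posed in \cite{Ryb18} only in the region $x=O(t^{1/3})$, for data that vanish on the right and have nonnegative spectrum.

Lemma \ref{Weyl} uses the Lax system in an essential way. We do not know whether a nonintegrable defocusing equation of KdV type admits a classification of the same kind.

\end{document}
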